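\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathbf i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\eps}{\varepsilon}

\title{Mesoscopic Spectral Fluctuations of Sparse Gram Matrices with a Variance Profile: A Phase Transition at Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
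\maketitle

\begin{abstract}
We study the Gram matrix $\mathbf S_n=\mathbf Y_n\mathbf Y_n^*$ when $\mathbf Y_n$ has complex Gaussian entries with a block variance profile, thinned by a Bernoulli mask that leaves a bounded mean number of entries in each row. We prove a central limit theorem for linear spectral statistics on every scale between the eigenvalue spacing and the global scale. It holds for every mean degree, for compactly supported test functions of bounded variation, with a deterministic centering, and at every positive energy outside a discrete set.

The limit is a white noise whose intensity undergoes a phase transition. The phase at energy $E$ is decided by a growth rate $\Lambda(E)$ of products of random $2\times2$ matrices. Where $\Lambda(E)<1$, the intensity is the full density of eigenvalues. Where $\Lambda(E)>1$, it is the strictly smaller density contributed by the finite components of the mask. Both phases occur when the mean degree is large, and the variance then jumps at a mobility edge. We also show that the limiting density is real analytic on $(0,\infty)$, and we prove a local law with optimal error at all positive energies. As an application, we obtain a test for the phase that uses one channel realization and no knowledge of the profile.
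\end{abstract}

\section{Introduction}

Let $\mathbf Y_n=(y_{ij})$ be the $p\times n$ random matrix with entries
\begin{equation}\label{model}
y_{ij}=\frac1q\,b_{ij}w_{ij},
\end{equation}
where the $b_{ij}$ are independent Bernoulli variables with mean $q^2/n$, and the $w_{ij}$ are independent and centered with variances $\sigma_{ij}^2$. A row has $q^2$ nonzero entries on average. We are interested in the Gram matrix $\mathbf S_n=\mathbf Y_n\mathbf Y_n^*$ at the sparse end of this family, where $q$ stays fixed as $n\to\infty$.

For complex Gaussian $w_{ij}$, the matrix $\mathbf Y_n$ is a multiple-input multiple-output (MIMO) Rayleigh channel in which a typical antenna is linked to boundedly many others. The eigenvalues of $\mathbf S_n$ are the gains of its parallel subchannels. The mutual information is a linear spectral statistic (LSS) of the whole spectrum. The number of subchannels with gain in a short interval is an LSS of a small part of it. Statistics of the second kind, called mesoscopic, should reveal whether the subchannels are confined to a few antennas or shared among many.

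On the global scale, central limit theorems (CLTs) for LSS are known for sample covariance matrices \cite{BS}, for the mutual information under a variance profile \cite{HLN}, and for symmetric matrices of bounded mean degree \cite{ST,BGM}. Wang, Pan and Jiang \cite{WPJ} treated the model \eqref{model} with analytic test functions and $q\ge n^\phi$, $\phi>1/4$. They found that the form of the fluctuations changes when $q^2/n\to0$. Mesoscopic CLTs are known for Wigner matrices \cite{HK} and for sparse matrices of polynomially growing degree \cite{He}; see \cite{Lee} for regular graphs. They rest on local laws. For matrices with independent entries, these have been proved for degrees of logarithmic or larger order \cite{EKYY,HKM}, and recently, at a random bulk energy, for any diverging degree \cite{BCHHK}. Fixed degree is well understood for regular graphs \cite{HHW}. In all these local laws the diagonal of the resolvent is essentially deterministic. For \eqref{model} with fixed $q$ it remains random, and localized and extended states are expected to be separated by mobility edges \cite{ACAT,MF}. Absolutely continuous spectrum is known to exist on Galton--Watson trees of large mean degree \cite{AB}. Mobility edges have been established for the Anderson model on regular trees and regular graphs of large degree \cite{AL,LL}. Their effect on the variance of eigenvalue counts has been studied by the replica method \cite{MP}. We know of no mesoscopic CLT for a bounded-degree ensemble that covers both sides of a mobility edge.

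We prove such a theorem. To each energy $E>0$ we attach a number $\Lambda(E)$, which defines two regimes:
\begin{enumerate}
\item[(1)] the \emph{localized regime}, where $\Lambda(E)<1$, and
\item[(2)] the \emph{delocalized regime}, where $\Lambda(E)>1$.
\end{enumerate}
The remaining energies form a discrete set.

There are three contributions. First, for every $q>0$ we prove that the limiting density is analytic on $(0,\infty)$, and that the number of eigenvalues in an interval $J$ differs from its deterministic equivalent by $O(\sqrt{n|J|})$ in $L^2$. This order is optimal. Second, we prove a CLT in windows of any width $\eta$ with $n^{-1}\ll\eta\ll1$, for a class of test functions that includes indicators. Third, we identify the variance. In the localized regime it is that of a Poisson process with the density of all the eigenvalues. In the delocalized regime only the finite components contribute to the leading order. The variance is therefore discontinuous in $E$ at a mobility edge, although the density is analytic there.

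The proofs draw on several earlier ideas. The functional equation for the resolvent goes back to \cite{RB,KSV}, and an equation of this kind was used for a local law of L\'evy matrices in \cite{BG}. We show that it is stable at every positive energy by adapting the dilation argument of Earle and Hamilton \cite{EH}. The number $\Lambda$ is the analogue of the eigenvalue in \cite{ACAT,AL}, realized here through an operator of Kunz--Souillard type \cite{KS}. We use spectral averaging \cite{SW}, fractional moments \cite{AM} and the resonance mechanism of \cite{AW}. The main work is to carry these out on the finite matrix, down to the eigenvalue spacing.

Section 2 sets up the model. Section 3 states the main theorems, and Section 4 gives an application to testing. The proofs of the main theorems are in the Appendix.

\section{The model and preliminaries}

\subsection{The model}

We consider \eqref{model} under two assumptions.

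\begin{assumption}\label{a1}
The rows and the columns are divided into finitely many types, no type containing both. There are $n_a=c_an+O(1)$ indices of type $a$, where $c_a>0$. The $c_a$ sum to $c$ over the row types and to $1$ over the column types. The $w_{ij}$ are independent, and $w_{ij}\sim\mathcal{CN}(0,\sigma_{ab}^2)$ with $\sigma_{ab}>0$ when row $i$ has type $a$ and column $j$ has type $b$.
\end{assumption}

\begin{assumption}\label{a2}
The $b_{ij}$ are independent Bernoulli variables with mean $q^2/n$, independent of $(w_{ij})$, and $q>0$ is fixed.
\end{assumption}

Put $N=p+n$ and
\[
H=\begin{pmatrix}0&\mathbf Y_n\\ \mathbf Y_n^*&0\end{pmatrix}.
\]
The positive eigenvalues of $H$ are the square roots of those of $\mathbf S_n$. Throughout, $E$ is an energy of $\mathbf S_n$ and $x=\sqrt E$ is the corresponding energy of $H$. We regard $H$ as a weighted bipartite graph on $N$ vertices.

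If one of $a,b$ is a row type and the other a column type, set $d_{ab}=q^2c_b$ and $\theta_{ab}=\theta_{ba}=\sigma_{ab}^2/q^2$. Otherwise set $d_{ab}=0$. With $\bar c_a=c_a/(1+c)$ we have $\bar c_ad_{ab}=\bar c_bd_{ba}$. The neighborhood of a uniformly chosen vertex converges in law to the following Galton--Watson tree $\mathsf T$. The root has type $a$ with probability $\bar c_a$. A vertex of type $a$ has a Poisson$(d_{ab})$ number of children of type $b$. An edge between types $a$ and $b$ has a uniform phase and a squared modulus $\xi$ that is exponential with mean $\theta_{ab}$. The tree is infinite with positive probability if and only if $cq^4>1$.

\subsection{Notations}

We write $\ii=\sqrt{-1}$, and $\C^+$ for the open upper half-plane. For $z\in\C^+$, let $G=G(z)=(H-z)^{-1}$, $m_n(z)=N^{-1}\Tr G$ and $W_u=-1/G_{uu}$. A superscript $(U)$ means that the vertices in $U$ are deleted, and $\E_u$ is the conditional expectation given $H^{(u)}$. The connected component of $u$ is $\mathsf C_u$. The number of eigenvalues of $\mathbf S_n$ in $J$ is $\mathcal N(J)$.

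The letter $C$ denotes a constant independent of $n$, and $o_P(1)$ a quantity tending to zero in probability. We use the ray and the function
\[
\Gamma=\{re^{\ii\pi/8}:r>0\},\qquad h_t(w)=\frac{\ii t}{w+\ii t}.
\]
The proofs use only $n_a=c_an+O(1)$, so they also apply to minors of $H$ with boundedly many deleted vertices.

\subsection{Preliminary results}

Fix a vertex $u$. Let $y$ be the $u$-th column of $H$, and put $G'=G^{(u)}$ and $\eta=\Im z$. The Schur complement formula gives, for $v\ne u$,
\begin{equation}\label{schur}
W_u=z+y^*G'y,\qquad Ge_u=G_{uu}(e_u-G'y),\qquad Ge_v=G'e_v-(y^*G'e_v)\,Ge_u.
\end{equation}
Put $P_u=\eta\,\partial_zW_u=\eta(1+y^*G'^2y)$. Then \eqref{schur} and the identity $\Im G=\eta G^*G$ yield
\begin{equation}\label{ward}
\|Ge_u\|^2=\frac{\Im G_{uu}}\eta,\quad \sum_{v\ne u}|G_{vv}-G'_{vv}|\le\frac1\eta,\quad \Tr G-\Tr G'=\frac{G_{uu}P_u}\eta,\quad |P_u|\le\Im W_u .
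\end{equation}

The next lemma performs the average over the Gaussian weights at one vertex.

\begin{lemma}\label{gauss}
Let $\mathbf g\sim\mathcal{CN}(0,I_k)$ with $k\ge0$, and let $A$ be a $k\times k$ matrix with $\Im A\ge0$. Put $W=z+\mathbf g^*A\mathbf g$, where $z\ne0$ lies in the closed first quadrant.
\begin{enumerate}
\item For $t\in\Gamma\cup(0,\infty)$, and also for $t=0$ if $\Im z>0$,
\begin{equation}\label{rot}
\E\frac{\ii}{W+\ii t}=\int_\Gamma e^{\ii sz-st}\det(I-\ii sA)^{-1}\dd s .
\end{equation}
For $s\in\Gamma$ we have $\|(I-\ii sA)^{-1}\|\le2$ and $|e^{\ii sz}|\le e^{-|sz|/3}$.
\item Conditionally on the direction $\mathbf g/\|\mathbf g\|$, we have $\Pp(|W|\le\eps)\le12\cdot2^k\eps/|z|$. If $\Im z>0$, then also $|\E W^{-1}|\le3\cdot2^k/|z|$.
\end{enumerate}
\end{lemma}

Call an event or a variable \emph{angular at $u$} if it is determined by $H^{(u)}$, the set of neighbors of $u$, and the direction of $y$. The degree of $u$ has bounded exponential moments. Part 2 therefore gives, for an angular event $\mathcal A$ and $0<\alpha<1$,
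\begin{equation}\label{apriori}
|\E_uG_{uu}|\le\frac C{|z|},\quad \E[\Im G_{uu};\mathcal A]\le\frac{C\,\Pp(\mathcal A)^{1/2}}{|z|},\quad \E_u|G_{uu}|^\alpha+\E_u|G_{uu}H_{vu}|^\alpha\le\frac C{|z|^\alpha}.
\end{equation}
The last bound remains true given that the edge $uv$ is present. The constants are the same for all minors of $H$.

\section{Main results}

\subsection{The limiting spectral distribution and the local law}

Let $\nu=(\nu_a)$ be a family of laws on $\C^+\cup\R\cup\{\infty\}$. Let $(\mathcal R_z\nu)_a$ be the law of
\begin{equation}\label{rde}
W=z-\sum_i\frac{\xi_i}{W_i}.
\end{equation}
Here $i$ runs over the children of a vertex of type $a$ in $\mathsf T$, and the $W_i$ are independent, with law $\nu_b$ for a child of type $b$. We put $1/\infty=0$, and $W=\infty$ if some $W_i=0$.

The \emph{transform} of $\nu$ is $\psi^\nu_a(t)=\int h_t\,\dd\nu_a$, $\Re t>0$. Let $\mathcal P$ be the set of all transforms. Applying \eqref{rot} with a diagonal matrix and averaging over the children gives $\psi^{\mathcal R_z\nu}=\Phi_z(\psi^\nu)$, where
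\begin{equation}\label{Phi}
\Phi_z(\psi)_a(t)=t\int_\Gamma e^{\ii sz-st}\exp\Big\{-\sum_bd_{ab}\psi_b(\theta_{ab}s)\Big\}\dd s .
\end{equation}

\begin{theorem}\label{local}
Suppose that Assumptions \ref{a1} and \ref{a2} hold.
\begin{enumerate}
\item If $\Re z>0$ and $\Im z\ge0$, the equation $\psi=\Phi_z(\psi)$ has exactly one solution $\psi(z)$ in $\mathcal P$. For $x>0$, $\psi(x)$ is the transform of the unique family $\nu(x)$ of laws on $\R$ with $\mathcal R_x\nu=\nu$.
\item The empirical spectral distribution of $H$ converges weakly in probability to a law $\mu$, whose Stieltjes transform at these $z$ is
\begin{equation}\label{m}
m(z)=\ii\sum_a\bar c_a\int_\Gamma e^{\ii sz}\exp\Big\{-\sum_bd_{ab}\psi_b(\theta_{ab}s;z)\Big\}\dd s.
\end{equation}
On $(0,\infty)$, $\mu$ has a real analytic density $\rho$. Thus the limiting density of $\mathbf S_n$ is $\varrho(E)=(1+c)\rho(\sqrt E)/(2c\sqrt E)$.
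\item For every compact interval $I\subset(0,\infty)$ there are $C,\eta_0>0$ such that
\begin{equation}\label{locallaw}
\E|m_n(z)-m(z)|^2\le\frac C{N\Im z},\qquad \E\Big|\mathcal N(J)-p\int_J\varrho\Big|^2\le Cn|J|
\end{equation}
for all $z\in I+\ii(0,\eta_0]$ and all intervals $J\subset I$.
\end{enumerate}
\end{theorem}

\subsection{The two regimes}

For a sequence of types $\mathbf a=(a_0,\dots,a_k)$, put $d(\mathbf a)=\prod_{j=1}^kd_{a_{j-1}a_j}$. Take independent variables $V_j\sim\nu_{a_j}(x)$ and exponential variables $\xi_j$ with mean $\theta_{a_{j-1}a_j}$, and set
\[
T_j=\frac1{\sqrt{\xi_j}}\begin{pmatrix}V_j&-\xi_j\\1&0\end{pmatrix}\in SL_2(\R),\qquad M_k=T_k\cdots T_1 .
\]
Write $\mathsf E^a[\,\cdot\,]=\sum_{\mathbf a:\,a_0=a}d(\mathbf a)\E[\,\cdot\,]$, and define
\begin{equation}\label{Lambda}
\Lambda(E)=\limsup_{k\to\infty}\Big(\max_a\mathsf E^a\|M_k\|^{-1}\Big)^{1/k},\qquad \mathcal M=\{E>0:\Lambda(E)=1\}.
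\end{equation}

For a finite rooted tree $\tau$ with types and with random weights as in $\mathsf T$, let $\rho_\tau$ be the density on $(0,\infty)$ of the expected spectral measure at the root. The contribution of the finite components to $\rho$ and to $\varrho$ is
\[
\rho_\fin=\sum_\tau\Pp(\mathsf T=\tau)\rho_\tau,\qquad \varrho_\fin(E)=\frac{(1+c)\,\rho_\fin(\sqrt E)}{2c\sqrt E}.
\]

\begin{theorem}\label{phases}
Suppose that Assumptions \ref{a1} and \ref{a2} hold.
\begin{enumerate}
\item The function $\Lambda$ is continuous on $(0,\infty)$ and tends to $0$ at infinity. The set $\mathcal M$ has no accumulation point in $(0,\infty)$.
\item Fix the $c_a$ and $\sigma_{ab}$. For each $E_0$, the Lebesgue measure of $\{0<E\le E_0:\Lambda(E)\le1\}$ tends to $0$ as $q\to\infty$.
\item The function $\varrho_\fin$ is continuous, and $0<\varrho_\fin\le\varrho$. If $cq^4>1$, then $\varrho_\fin<\varrho$ on all of $(0,\infty)$.
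\end{enumerate}
\end{theorem}

Since $\|M_k\|\ge1$, we have $\Lambda\le\sqrt c\,q^2$. So the condition $cq^4>1$ holds whenever the delocalized regime is nonempty.

\subsection{CLT on all mesoscopic scales}

For a test function $f$, an energy $E>0$ and a scale $\eta=\eta_n$, define
\[
L_n(f)=\frac1{\sqrt{p\eta}}\bigg\{\sum_{i=1}^pf\Big(\frac{\lambda_i(\mathbf S_n)-E}\eta\Big)-p\int_0^\infty f\Big(\frac{\lambda-E}\eta\Big)\varrho(\lambda)\,\dd\lambda\bigg\}.
\]
The following is our main result.

\begin{theorem}\label{main}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. Let $E\in(0,\infty)\setminus\mathcal M$, and let $\eta\to0$ with $n\eta\to\infty$. Let $f_1,\dots,f_k$ be real, compactly supported functions of bounded variation. Then $(L_n(f_j))_{j\le k}$ converges in distribution to a centered Gaussian vector $(X_{f_j})_{j\le k}$ with
\[
\operatorname{cov}(X_f,X_g)=\vartheta(E)\varrho(E)\int_\R fg,\qquad
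\vartheta(E)=\begin{cases}1,&\Lambda(E)<1,\\ \varrho_\fin(E)/\varrho(E),&\Lambda(E)>1.\end{cases}
\]
\end{theorem}

For an indicator, $\vartheta(E)$ is the ratio of the asymptotic variance of the count to its mean, known as the level compressibility. Since $\vartheta>0$, the second bound in \eqref{locallaw} has the optimal order. Taking $E_*=\sup\{E:\Lambda(E)>1\}$ in Theorem \ref{phases} gives the phase transition.

\begin{corollary}\label{jump}
If $q$ is large enough, there is $E_*\in\mathcal M$ such that
\[
\lim_{E\uparrow E_*}\vartheta(E)=\frac{\varrho_\fin(E_*)}{\varrho(E_*)}<1=\lim_{E\downarrow E_*}\vartheta(E).
\]
\end{corollary}

\begin{remark}
The names of the regimes refer to Propositions \ref{deloc} and \ref{loc}. At $z=x+\ii\eta$, the norm $\|Ge_u\|$ is tight in the localized regime. In the delocalized regime it is of order $\eta^{-1/2}$ for a typical vertex of the giant component.
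\end{remark}

\begin{remark}
Theorem \ref{main} makes no claim at the points of $\mathcal M$. In the delocalized regime it does not identify the lower-order fluctuations due to the giant component. The Gaussian law of the $w_{ij}$ is used throughout, and we do not treat other fading distributions.
\end{remark}

\section{Application to testing for localized subchannels}

Suppose that one realization of the channel is observed, and that $q$ and the variance profile are unknown. For $E\notin\mathcal M$ we wish to test
\[
\mathcal H_0:\Lambda(E)<1\qquad\text{against}\qquad\mathcal H_1:\Lambda(E)>1 .
\]
Fix $\ell\ge1$, put $\mathcal N_j=\mathcal N([E+(j-1)\eta,E+j\eta))$, and define
\[
\mathcal D_n=\sum_{j=1}^\ell\frac{(\mathcal N_{2j}-\mathcal N_{2j-1})^2}{\mathcal N_{2j}+\mathcal N_{2j-1}} .
\]

\begin{theorem}
Under Assumptions \ref{a1} and \ref{a2}, if $n\eta\to\infty$ and $n\eta^3\to0$, then $\mathcal D_n$ converges in distribution to $\vartheta(E)\chi^2_\ell$.
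\end{theorem}

\begin{proof}
Since $\varrho$ is analytic, the centerings of adjacent counts differ by $O(n\eta^2)=o(\sqrt{n\eta})$. By Theorem \ref{main}, the variables $(\mathcal N_{2j}-\mathcal N_{2j-1})/\sqrt{2p\eta\varrho(E)}$ converge to independent $N(0,\vartheta(E))$ variables. Also $\mathcal N_j/(p\eta\varrho(E))\to1$ in probability.
\end{proof}

We reject $\mathcal H_0$ when $\mathcal D_n$ is below the $\alpha$-quantile $\chi^2_{\ell,\alpha}$. The asymptotic level is $\alpha$. The asymptotic power is $\Pp(\chi_\ell^2<\chi^2_{\ell,\alpha}/\vartheta(E))$, which tends to $1$ as $\ell\to\infty$.

\appendix
\section{Proofs}

\subsection{Proof of Lemma \ref{gauss}}

We have $\ii/(W+\ii t)=\int_0^\infty e^{\ii s(W+\ii t)}\dd s$, and $\E e^{\ii s\mathbf g^*A\mathbf g}=\det(I-\ii sA)^{-1}$ for $s>0$. If $0\le\arg s\le\pi/8$, the numerical range of $I-\ii sA$ is at distance at least $\cos(\pi/8)$ from $0$. The integrand decays exponentially in this sector, so the path can be turned to $\Gamma$. This proves part 1.

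Given the direction $\hat{\mathbf g}$, the variable $W$ has the same law as for the scalar matrix $(\hat{\mathbf g}^*A\hat{\mathbf g})I$. Use \eqref{rot} with $t=\eps$ and with $t=0$, and note that $\Im(-1/(W+\ii\eps))\ge1/(4\eps)$ when $|W|\le\eps$. This proves part 2. \qed

\subsection{Proof of Theorem \ref{local}}

Let $\mathscr H$ be the Hilbert space of families $\psi=(\psi_a)$ of functions on $\Gamma$, with
\[
\|\psi\|^2=\sum_a\int_\Gamma|\psi_a(t)|^2(1+|t|)^{-4}|\dd t| .
\]
The set $\mathcal P$ is convex and compact in $\mathscr H$, and its elements are bounded by $2$ on $\Gamma$. Replacing a point $w\in\C^+$ by the Cauchy law with center $\Re w$ and width $\Im w$ does not change a transform. We call this operation \emph{sweeping}. Each element of $\mathcal P$ is thus the transform of exactly one family of laws on $\R\cup\{\infty\}$.

The linearization $L$ of $\Phi_z$ at $\psi\in\mathcal P$ is a Hilbert--Schmidt operator, continuous in $(z,\psi)$. Taylor's formula in \eqref{Phi} gives, for uniformly bounded $\psi'$,
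\begin{equation}\label{quad}
\|\Phi_z(\psi')-\Phi_z(\psi)-L(\psi'-\psi)\|\le C\|\psi'-\psi\|^2 .
\end{equation}
Moreover, $\Phi_z$ is locally Lipschitz in $z$.

\emph{Step 1: $\Im z>0$.} For large $|z|$ in the first quadrant, $\Phi_z$ has Lipschitz constant at most $C|z|^{-1/2}$ on $\mathcal P$. For each $\nu$ and $t$, the functions $z\mapsto\psi_a^{\mathcal R_z^j\nu}(t)$ are holomorphic on $\C^+$ and bounded uniformly in $j$. By Vitali's theorem they converge on all of $\C^+$ to a limit $\psi(z)$ that does not depend on $\nu$. In the first quadrant, $\psi(z)$ is therefore the only fixed point of $\Phi_z$ in $\mathcal P$, and it attracts every element of $\mathcal P$.

\emph{Step 2: a minorization at a real energy $x>0$.} By compactness and Step 1, $\Phi_x$ has a fixed point $\psi^\nu\in\mathcal P$. We take $\nu$ on $\R\cup\{\infty\}$, so that $\mathcal R_x\nu=\nu$. Put $\omega(y)=\log(2+1/|y|)/(1+y^2)$ and $\lambda_0=\delta_x+\omega(y-x)\dd y$. We claim that, for every family $\nu'$ on $\R\cup\{\infty\}$,
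\begin{equation}\label{minor}
\nu_a\le C\lambda_0,\qquad(\mathcal R_x^4\nu')_a\ge C^{-1}\lambda_0 .
\end{equation}

Lemma \ref{gauss} gives $\nu_a(|W|\le\eps)\le C\eps$. Then \eqref{rde} gives $\nu_a(|W|>t)\le C/t$, so $\nu_a$ is carried by $\R$. The density of $-\xi/W$ at $y$ is
\begin{equation}\label{dens}
\theta^{-1}\E\big[|W|e^{-|yW|/\theta};\,yW<0\big],
\end{equation}
and the two tail bounds make it at most $C\omega(y)$. Since $\omega*\omega\le C\omega$, summing over the number of children proves the first inequality.

For the second, keep only the cases of no child and one child. Each application of $\mathcal R_x$ creates an atom at $x$. After two applications the density is bounded below on $[-x/2,x/2]$, because $x-\xi/x$ has a positive density on $(-\infty,x)$. By \eqref{dens}, it is at least $C^{-1}(1+y^2)^{-1}$ after three applications, and at least $C^{-1}\omega(y-x)$ after four.

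\emph{Step 3: contraction and uniqueness.} By \eqref{minor}, there is $\eps_0\in(0,1)$ such that $\mathcal R_x^4\nu'\ge\eps_0\nu$ for all $\nu'$. Hence
\[
\widetilde\Phi=(\Phi_x^4-\eps_0\psi^\nu)/(1-\eps_0)
\]
maps $\mathcal P$ into itself and fixes $\psi^\nu$. Its linearization there is $L^4/(1-\eps_0)$.

Fix $w\in\C^+$ and a type $b$. By \eqref{minor}, $\nu_b$ dominates $\eps$ times the Cauchy law attached to $w$, for some $\eps>0$. So adding $\eps(h_t(w+\zeta)-h_t(w))$ to the $b$-th component of $\psi^\nu$ gives an element $\psi_\zeta\in\mathcal P$ whenever $|\zeta|<\Im w$. The maps $\zeta\mapsto\widetilde\Phi^j(\psi_\zeta)$ are holomorphic and bounded uniformly in $j$. Cauchy's estimate at $\zeta=0$ gives
\begin{equation}\label{EH}
\|L^{4j}f\|\le C_f(1-\eps_0)^j,
\end{equation}
where $f$ has $b$-th component $t/(w+\ii t)^2$ and its other components vanish.

These $f$ span a dense subspace. Indeed, suppose that $g$ is orthogonal to all of them. The Cauchy transform of the finite measure $t\,\overline{g_b(t)}(1+|t|)^{-4}|\dd t|$ then has zero derivative on a half-plane. So it vanishes off $\Gamma$, and $g_b=0$. Testing \eqref{EH} against eigenvectors of the compact operator $L^*$ now shows that $L$ has spectral radius less than $1$.

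Choose an equivalent norm in which $\|L\|<1$. By \eqref{quad}, for $z$ near $x$ the map $\Phi_z$ preserves the part of $\mathcal P$ within distance $C|z-x|$ of $\psi^\nu$. Step 1 then gives $\|\psi(z)-\psi^\nu\|\le C|z-x|$ for $z\in\C^+$ near $x$. Thus $\psi^\nu=\lim_{z\to x}\psi(z)$ is unique. This proves part 1, and shows that $\psi(z)$ is continuous up to $(0,\infty)$.

\emph{Step 4: stability and analyticity.} Let $L_z$ be the linearization at $\psi(z)$. For $\eta_0\le1$ small enough and $z\in I+\ii[0,\eta_0]$, we have
\begin{equation}\label{stab}
\|(1-L_z)^{-1}\|\le C,\qquad\|\psi-\psi(z)\|\le C\|\psi-\Phi_z(\psi)\|\quad\text{for all }\psi\in\mathcal P .
\end{equation}
The first bound follows from Step 3 by continuity. Together with \eqref{quad}, it gives the second for $\psi$ near $\psi(z)$. For the other $\psi$, the right side is bounded below, by compactness and uniqueness.

The map $(z,\psi)\mapsto\Phi_z(\psi)$ is holomorphic on $L^\infty(\Gamma)$, for $z$ in a complex neighborhood of $x$. From \eqref{Phi} we get $|L_xf(t)|\le C|t|\|f\|$, and then $|L_x^2f(t)|\le C\|f\|$. So $(1-L_x)^{-1}=1+L_x+L_x^2(1-L_x)^{-1}$ is bounded on $L^\infty(\Gamma)$. The implicit function theorem gives a holomorphic $L^\infty(\Gamma)$-valued solution near $x$. By \eqref{quad} and the first bound in \eqref{stab}, it coincides with $\psi(z)$ for $\Im z\ge0$. Hence the function $m$ in \eqref{m} continues analytically across $(0,\infty)$.

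\emph{Step 5: the approximate equation.} Let $z\in I+\ii(0,\eta_0]$ and $\eta=\Im z$, and assume for now that $N\eta\ge1$. For a set $U$ of vertices define
\[
\psi^{(U)}_{n,a}(t)=\frac1{n_a}\sum_{v\notin U\text{ of type }a}h_t(W_v^{(U)}),\qquad\psi_n=\psi_n^{(\emptyset)} .
\]
These belong to $\mathcal P$, since $h_t(\infty)=0$. On $\Gamma$, the function $h_t(W)=1-(1-\ii tG)^{-1}$ is $4|t|$-Lipschitz in $G=-1/W$. By \eqref{ward}, deleting one more vertex changes $\psi^{(U)}_{n,a}(t)$ by at most $C(1+|t|)/(N\eta)$. In particular,
\begin{equation}\label{del}
\|\psi_n^{(U)}-\psi_n^{(U\cup\{u\})}\|\le C_0/(N\eta).
\end{equation}

Let $u$ have type $a$. Given $H^{(u)}$ and the $k$ neighbors of $u$, apply \eqref{rot}. The matrix $A$ is the restriction of $G^{(u)}$ to the neighbors, multiplied on both sides by the standard deviations of the weights. Split $A=A_0+A_1$ into its diagonal and off-diagonal parts. The derivative of $\lambda\mapsto\det(I-\ii s(A_0+\lambda A_1))^{-1}$ vanishes at $0$. Its second derivative on $[0,1]$ is at most $C^k|s|^2\|A_1\|_{\rm HS}^2$. After averaging over the neighbors, the error made by dropping $A_1$ is therefore at most
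\[
\frac{C|s|^2}{N^2}\sum_{v,v'}|G^{(u)}_{vv'}|^2\le C|s|^2\,\frac{1+\Im m_n}{N\eta}.
\]
The average of $\det(I-\ii sA_0)^{-1}$ is $\exp\{-\sum_bd_{ab}\psi^{(u)}_{n,b}(\theta_{ab}s)\}+O(1/N)$. Put $\mathcal E=\min\{1,(1+\Im m_n)/(N\eta)\}$, so that $\E\mathcal E^2\le\E\mathcal E\le C/(N\eta)$ by \eqref{apriori}. We have shown that
\[
\E_uh_t(W_u)=\Phi_z(\psi_n)_a(t)+O\big((1+|t|)\mathcal E\big).
\]
In the same way, $N^{-1}\sum_u\E_uG_{uu}$ equals the right side of \eqref{m}, with $\psi_n$ in place of $\psi(z)$, up to $O(\mathcal E)$.

Let $Z_a(t)=n_a^{-1}\sum_{u\text{ of type }a}(1-\E_u)h_t(W_u)$. In an off-diagonal term $(u,v)$ of $\E|Z_a(t)|^2$ we may subtract $h_t(W_v^{(u)})$ from $h_t(W_v)$, because $(1-\E_v)h_t(W^{(u)}_v)$ depends only on $H^{(u)}$. Summing over $v$ with \eqref{ward} gives $\E|Z_a(t)|^2\le C(1+|t|)/(N\eta)$. Since $\|\psi_n-\Phi_z(\psi_n)-Z\|\le C\mathcal E$, the bound \eqref{stab} yields
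\begin{equation}\label{psilaw}
\E\|\psi_n-\psi(z)\|^2\le C/(N\eta).
\end{equation}

\emph{Step 6: end of the proof.} By \eqref{quad} and \eqref{stab},
\[
\psi_n-\psi(z)=(1-L_z)^{-1}Z+O\big(\mathcal E+\|\psi_n-\psi(z)\|^2\big).
\]
Insert this into the linearization of \eqref{m}. A bounded linear functional of $Z$ is an average of terms $(1-\E_u)\beta_u$ with bounded $\beta_u$. Hence
\begin{equation}\label{expand}
m_n-m=\frac1N\sum_u(1-\E_u)(G_{uu}+\beta_u)+R,\qquad|\beta_u|\le C,\qquad\E|R|+\E|R|^2\le\frac C{N\eta}.
\end{equation}
For $N\eta<1$ this holds with $\beta_u=0$, since $R$ is then bounded by \eqref{apriori}.

Multiply \eqref{expand} by $\overline{m_n-m}$ and take expectations. In the $u$-th term we may replace $m_n-m$ by $m_n-N^{-1}\Tr G^{(u)}$. By \eqref{ward}, its modulus is at most $\Im G_{uu}/(N\eta|G_{uu}|)$. Using \eqref{apriori}, we get
\[
\E|m_n-m|^2\le\frac C{N\eta}+\Big(\frac C{N\eta}\,\E|m_n-m|^2\Big)^{1/2}.
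\]
This is the first bound in \eqref{locallaw}. Part 2 follows from it, from Step 4, and from $\E\Tr H^2\le CN$.

Finally, let $J=[x_1,x_2]$ have length at most $\eta_0$. Let $\gamma$ run from $x_1$ up to height $|J|$, across, and down to $x_2$. Then
\begin{equation}\label{contour}
1_J(\lambda)=\frac1\pi\Im\int_\gamma\frac{\dd z}{\lambda-z}\qquad(\lambda\ne x_1,x_2).
\end{equation}
The endpoints are almost surely not eigenvalues, by \eqref{apriori}. By Minkowski's inequality, the centered number of eigenvalues of $H$ in $J$ has $L^2$ norm at most $CN\int_\gamma(N\Im z)^{-1/2}|\dd z|\le C\sqrt{N|J|}$. Subdividing longer intervals and squaring the eigenvalues gives the second bound. \qed

\subsection{Proof of Theorem \ref{phases}}

Given $W_0=w\ne0$, define $W_j=V_j-\xi_j/W_{j-1}$ and $\Pi_k(w)=\prod_{j=1}^k\sqrt{\xi_j}/|W_j|$. For $w\in\R\cup\{\infty\}$, induction on $k$ gives
\begin{equation}\label{cocycle}
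M_k(1,1/w)^T=\pm\,\Pi_k(w)^{-1}(1,1/W_k)^T .
\end{equation}

\emph{Step 1: $\Lambda$ is a spectral radius.} On families of functions in $L^2(\R)$ define
\[
(\mathcal Kf)_a(w)=\sum_bd_{ab}\,\E\Big[\frac{\sqrt\xi}{|w|}f_b\Big(V-\frac\xi w\Big)\Big],
\]
where $V\sim\nu_b(x)$ and $\xi$ is exponential with mean $\theta_{ab}$. For fixed $V$ and $\xi$ the map inside the expectation is unitary, so $\mathcal K$ is bounded. It preserves positivity.

We show that $\mathcal K^3$ is compact. Each entry of $\mathcal K$ is a multiple of $\mathcal J\,\E\tau_V$. Here $\tau_V$ is a translation, and $\mathcal J$ has the kernel $\theta^{-1}|wy|^{1/2}e^{-|wy|/\theta}1_{\{wy<0\}}$. Let $\chi_0$ and $\chi_\infty$ be the indicators of $\{|w|<\eps\}$ and $\{|w|>1/\eps\}$. Direct integration shows that $\mathcal J-\chi_0\mathcal J\chi_\infty-\chi_\infty\mathcal J\chi_0$ is Hilbert--Schmidt. If $V\ne0$ and $\eps$ is small, then $\chi_0\tau_V\chi_0=\chi_0\tau_V\chi_\infty=\chi_\infty\tau_V\chi_0=0$. Hence $\mathcal J\tau_V\mathcal J'\tau_{V'}\mathcal J''$ is compact whenever $V,V'\ne0$. Its average over $V,V'$ is compact as well, by dominated convergence on weakly null sequences.

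Let $\phi_a(w)=(1+w^2)^{-1/2}$ for every $a$, and $\mathbf e_\varphi=(\cos\varphi,\sin\varphi)^T$. Then
\[
\langle\phi,\mathcal K^k\phi\rangle=\sum_a\mathsf E^a\int_0^\pi\|M_k\mathbf e_\varphi\|^{-1}\dd\varphi .
\]
The integral lies between $\pi\|M_k\|^{-1}$ and $C_\alpha\|M_k\|^{-\alpha}$, for every $\alpha<1$. By H\"older's inequality, $\Lambda=\limsup_k\langle\phi,\mathcal K^k\phi\rangle^{1/k}$. In particular, $\Lambda$ is at most the spectral radius $r$ of $\mathcal K$.

Since $\mathcal K$ is positive, $r$ belongs to its spectrum \cite[Proposition V.4.1]{Sch}. If $r>0$, it is a pole of the resolvent, because $\mathcal K^3$ is compact. The leading Laurent coefficient $Q$ at $r$ is a nonzero positive operator. As $\phi>0$ everywhere, $\langle\phi,Q\phi\rangle>0$. So $\sum_k\lambda^{-k-1}\langle\phi,\mathcal K^k\phi\rangle\to\infty$ as $\lambda\downarrow r$, and $\Lambda=r$.

\emph{Step 2: part 1.} Conjugate $\mathcal K$ by the dilation $w\mapsto xw$. This replaces $\xi$ by $\xi/x^2$ and $V$ by $V/x$. The density of $\xi/x^2$ is analytic in $x$ with values in $L^1$, so $\mathcal J$ is analytic in operator norm. The operator $\E\tau_{V/x}$ is the Fourier multiplier
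\[
\E e^{\ii tV/x}=e^{\ii t}\exp\Big\{-\sum_{b'}d_{bb'}\psi_{b'}(\theta_{bb'}t/x;x)\Big\}\qquad(t>0),
\]
with the conjugate values for $t<0$. Express $\psi(\theta t/x;x)$ by \eqref{Phi} through the values of $\psi(x)$ on $\Gamma$. By Step 4 of the previous proof, the result is holomorphic in $x$ near the positive axis, and bounded uniformly in $t>0$. So the conjugated operator is real analytic in $x$ in operator norm. Its cube is compact, and hence $\Lambda$ is continuous.

By \eqref{cocycle}, $\|M_k\|\ge\max\{1,\Pi_k(\infty)^{-1}\}$, so $\|M_k\|^{-1}\le\Pi_k(\infty)^{1/2}$. Represent each $V_j$ by \eqref{rde}. Lemma \ref{gauss} then bounds the conditional mean of each factor $(\sqrt{\xi_j}/|W_j|)^{1/2}$ by $Cx^{-1/2}$, with $C$ independent of $x$. Thus $\Lambda\le Cx^{-1/2}$.

The analytic Fredholm theorem \cite[Theorem VI.14]{RS} says that a holomorphic family of compact operators on a connected domain has the eigenvalue $1$ either everywhere or on a discrete set. The holomorphic extension of $\mathcal K^3$ is compact, by the identity theorem modulo compact operators. At points of $\mathcal M$ it has the eigenvalue $1$, and for large $x$ it does not. So $\mathcal M$ is discrete.

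\emph{Step 3: part 2.} In this step $q\ge1$ and the constants do not depend on $q$. Fix a row type $a$ and a column type $b$, and put $h(z)=\psi_a(1;z)\psi_b(1;z)$. We have $\|T_j\|\le(1+|V_j|)(1+\xi_j)/\sqrt{\xi_j}$, and $|\psi_{a_j}(1;x)|\le\E|V_j+\ii|^{-1}$. Hence $\E\|T_j\|^{-1}\ge|\psi_{a_j}(1;x)|/(Cq)$. Keeping only the types $a,b$ in \eqref{Lambda} gives
\[
\Lambda(x^2)^2\ge C^{-1}q^2|h(x)| .
\]
The function $h$ is holomorphic on $\C^+$, and $|h|\le1$. At $z=\ii$, iterate \eqref{rde} from $\delta_\ii$. Then $W$ is purely imaginary and $1\le|W|\le1+\sum_i\xi_i$. The mean of this sum is bounded in $q$, so $h(\ii)\ge1/C$. By subharmonicity,
\[
-\log C\le\int_\R\frac{\log|h(x)|}{\pi(1+x^2)}\,\dd x\le\log\frac C{q^2}\int_{\{x>0:\,\Lambda(x^2)\le1\}}\frac{\dd x}{\pi(1+x^2)} .
\]
The last integral is therefore $O(1/\log q)$.

\emph{Step 4: part 3.} Let $W_\tau(z)$ be computed by \eqref{rde} on the finite tree $\tau$. By Lemma \ref{gauss}, it is almost surely finite and nonzero at $z=x$. Apply \eqref{rot} at the root. It shows that $\E[-1/(W_\tau(z)+\ii t)]$ extends continuously to $(z,t)=(x,0)$, and is bounded by $C2^k$ if the root has degree $k$. So $\rho_\tau$ and $\rho_\fin$ are continuous, and a single edge gives $\rho_\fin>0$.

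Let $\nu_a^\fin$ be the law of $W_{\mathsf T}(x)$ for a root of type $a$, restricted to the event that $\mathsf T$ is finite. Iterating $\nu=\mathcal R_x\nu$ shows that $\nu_a^\infty:=\nu_a-\nu_a^\fin\ge0$. By the continuity just proved and by \eqref{m},
\[
\pi\big(\rho(x)-\rho_\fin(x)\big)=\lim_{t\downarrow0}\sum_a\bar c_a\int\frac t{w^2+t^2}\,\nu_a^\infty(\dd w)\ge0 .
\]
If $cq^4>1$, every $\nu_b^\infty$ is nonzero. Consider a root with exactly two children, one drawn from $\nu_b^\infty$ and one from $\nu_b^\fin$. As in the proof of \eqref{minor}, the term $-\xi/W$ of the second has a density of at least $C^{-1}(1+y^2)^{-1}$. So $\nu_a^\infty$ dominates a multiple of Lebesgue measure near $0$, and the limit is positive. \qed

\subsection{Two consequences of the value of $\Lambda$}

\begin{lemma}\label{products}
\begin{enumerate}
\item If $\Lambda(E)<1$, there is $\alpha\in(0,1)$ such that
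\[
B_k:=\sum_{\mathbf a}d(\mathbf a)\sup_{w\in(\R\setminus\{0\})\cup\{\infty\}}\E\,\Pi_k(w)^\alpha\longrightarrow0\qquad(k\to\infty).
\]
\item If $\Lambda(E)>1$, there is $k$ such that $\mathsf E^a1_{\{\|M_k\mathbf e\|<1/2\}}\ge4$ for every type $a$ and every unit vector $\mathbf e\in\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We first show that, for unit vectors $\mathbf l,\mathbf e$ and $\alpha<1$,
\begin{equation}\label{three}
\E|\mathbf l^TT_3T_2T_1\mathbf e|^{-\alpha}\le C .
\end{equation}
With $l'=l_1V_3+l_2$, the quantity $\sqrt{\xi_1\xi_2\xi_3}\;\mathbf l^TT_3T_2T_1\mathbf e$ equals
\[
l'e_1(V_1V_2-\xi_2)-l_1e_1V_1\xi_3-l'e_2V_2\xi_1+l_1e_2\xi_1\xi_3 .
\]
This is affine in each $\xi_j$, and one of its coefficients has modulus at least $C^{-1}\min\{1,|V_1|,|V_2|\}/(1+|V_3|)$. Apply the bound $\E\,\xi^{\alpha/2}|A+B\xi|^{-\alpha}\le C\max\{|A|,|B|\}^{-\alpha}$ three times. Then use $\E|V_j|^{\pm\alpha}<\infty$, which follows from \eqref{minor}. This gives \eqref{three}.

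By \eqref{cocycle}, $\Pi_k(w)^{-1}$ is the modulus of the first coordinate of $M_k(1,1/w)^T$. Apply \eqref{three} to the last three factors of $M_k$ and then to the first three. This yields $\E\,\Pi_k(w)^\alpha\le C\,\E\|T_{k-3}\cdots T_4\|^{-\alpha}$. By H\"older's inequality, $\limsup B_k^{1/k}\le\Lambda^\alpha(\sqrt c\,q^2)^{1-\alpha}$, which is less than $1$ for $\alpha$ near $1$.

2. By \eqref{minor}, the law of $(V_j,\xi_j)$ dominates a positive continuous density on $\R\times(0,\infty)$. If $e'_1\ne0$, the map $(V_2,\xi_2)\mapsto T_2\mathbf e'$ is a diffeomorphism onto the half-plane $\{y_2e_1'>0\}$. Given $\mathbf e$ and $\mathbf u\ne0$, we can choose $T_1$ with $(T_1\mathbf e)_1\ne0$ and $T_3$ with $(T_3^{-1}\mathbf u)_2\ne0$. These are open conditions. By compactness, the symmetrized law of $T_3T_2T_1\mathbf e$ has a density bounded below on the annulus $\{1/16\le\|\mathbf u\|\le1/8\}$, uniformly in $\mathbf e$.

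Let $M\in SL_2(\R)$. If $\mathbf u$ is within an angle $1/\|M\|$ of the direction most contracted by $M$, then $\|M\mathbf u\|\le2\|\mathbf u\|$. Hence $\Pp(\|MT_3T_2T_1\mathbf e\|<1/2)\ge C^{-1}\|M\|^{-1}$, and
\[
\mathsf E^a1_{\{\|M_{j+5}\mathbf e\|<1/2\}}\ge C^{-1}\min_b\mathsf E^b\|M_{j+2}\|^{-1}\ge C^{-2}\max_b\mathsf E^b\|M_j\|^{-1}.
\]
The last step holds because any type can be reached from any other in one or two steps, and an extra factor $T$ at either end costs a constant. The right side is unbounded in $j$.
\end{proof}

\subsection{The resolvent in the delocalized regime}

\begin{proposition}\label{deloc}
Let $z=z_n\to x>0$, with $\eta=\Im z$ and $N\eta\to\infty$. Let $u=u_n$ be any vertex.
\begin{enumerate}
\item For every value of $\Lambda$, $P_u\to0$ in probability.
\item If $\Lambda(x^2)>1$, every subsequence has a further subsequence along which
\[
\lim_{\delta\to0,\,K\to\infty}\ \limsup_n\ \Pp\big(|\mathsf C_u|>K,\ \Im W_u<\delta\big)=0 .
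\]
\end{enumerate}
\end{proposition}

\begin{proof}
Vertices of the same type are exchangeable, so it suffices to consider a uniformly chosen vertex $o$.

\emph{Step 1: marks.} Put $\kappa_v=\Im G_{vv}/(1+|G_{vv}|^2)>0$. These numbers may tend to zero at an unknown rate, so we record their ranks. Let $\zeta_v$ be independent and uniform on $[1,2]$. Define $F(t)=N^{-1}\sum_v\Pp(\zeta_v\kappa_v>t\mid H)$ and $r_v=F(\zeta_v\kappa_v)$. The function $F$ is uniformly Lipschitz in $\log t$, and given $H$ the rank $r_o$ is uniform on $[0,1]$.

The \emph{mark} of $v$ consists of its type and $(W_v,P_v,r_v)$. Let $\mathcal L_n$ be the law of the mark of $o$ given $H$. By \eqref{apriori}, \eqref{schur} and \eqref{ward}, the variables $W_o$, $1/W_o$ and $P_o$ are tight. Pass to a subsequence along which $\mathcal L_n$ converges in distribution to a random law $\mathcal L$. By \eqref{psilaw}, the laws of $W$ given the type under $\mathcal L$ almost surely have transform $\psi(x)$.

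Deleting a given vertex $u$ changes $\mathcal L_n$ by $o_P(1)$, and changes $F$ uniformly by $o_P(1)$. For $W$ and $P$ this follows from the second bound in \eqref{ward} and Cauchy's estimate in $z$. For the ranks, use the last identity in \eqref{schur}. We have
\[
\E_u|y^*G'e_v|^2\le\frac CN\|G'e_v\|^2,\qquad\|Ge_u\|^2=\frac{\Im G_{uu}}\eta,
\]
and $\Im G_{uu}$ is tight. Since $N\eta\to\infty$, we get $\|Ge_v\|/\|G'e_v\|\to1$ in probability. So $\kappa_v$ changes by a factor $1+o_P(1)$ for all but a fraction $o_P(1)$ of the vertices $v$, which proves the claim.

\emph{Step 2: the limit around $o$.} Fix $k$. Explore the neighborhood of $o$, and delete in turn the vertices at distance less than $k$. Call the remaining minor $H'$, and call the vertices at distance $k$ \emph{boundary vertices}. Primes will refer to $H'$. At each stage the remaining minor is independent of the edges explored so far. So Step 1 applies to each deletion. By exchangeability, the boundary vertices behave as a uniform sample from $H'$ with the given types.

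It follows that, jointly with $\mathcal L_n\to\mathcal L$, the explored graph converges to the first $k$ generations of $\mathsf T$, independent of $\mathcal L$. The marks of the boundary vertices in $H'$ become conditionally independent samples from $\mathcal L$, given their types. The mark of $o$ in $H$ has conditional law $\mathcal L$. The entries of $G'$ and $\eta G'^2$ between distinct boundary vertices tend to $0$, because their squared moduli along row $v$ sum to at most $\Im G'_{vv}/\eta$.

Taking $k=1$ in \eqref{schur}, we see that almost surely $\mathcal L$ solves the distributional equations
\begin{equation}\label{limrde}
W=x-\sum_i\frac{\xi_i}{W_i},\qquad P=\sum_ip_i,\qquad\Im W=\sum_ij_i,
\end{equation}
where $p_i=\xi_iP_i/W_i^2$ and $j_i=\xi_i\Im W_i/|W_i|^2$. Also $|P|\le\Im W$. In the rest of the proof we condition on $\mathcal L$.

\emph{Step 3: $P=0$.} Let the root have type $a$ with probability $\bar c_a$, and put
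\[
Q_1=\E\,\frac1{|W|^2}\sum_lj_l\sum_{i\ne l}|p_i|,\qquad Q_2=\E\,\frac1{|W|^2}\sum_lj_l\Big|\sum_{i\ne l}p_i\Big| .
\]
Then $Q_2\le Q_1\le\E(\Im W)^2/|W|^2\le1$. Apply the Mecke formula for the Poisson family of children, to the index $i$ in $Q_1$ and to the index $l$ in $Q_2$. With independent marks $(W,P)$ and $(\widetilde W,\widetilde P)$ of types $a$ and $b$, this gives
\[
Q_1=\sum_{a,b}\bar c_ad_{ab}\,\E\frac{\xi\,|\widetilde P|\,\Im W}{|W\widetilde W-\xi|^2},\qquad
Q_2=\sum_{a,b}\bar c_ad_{ab}\,\E\frac{\xi\,|P|\,\Im\widetilde W}{|W\widetilde W-\xi|^2}.
\]
These are equal by symmetry. So the triangle inequality in $Q_2\le Q_1$ is almost surely an equality.

Consider a root with exactly three children, all of the same type and all with $P\ne0$. The equality shows that, within each type, $\arg(P/W^2)$ is constant on $\{P\ne0\}$. Suppose that this event has positive probability for some type. Consider then a root with one such child and one further child with $(W,P)=(x,0)$. The latter value is an atom of $\mathcal L$, by \eqref{limrde}. As the weight of the second child varies, the root keeps its value $P\ne0$, while its nonreal $W$ moves horizontally. So $\arg(P/W^2)$ is not constant at the root, a contradiction. This proves part 1.

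\emph{Step 4: if $\Lambda>1$, then $W$ is not real under $\mathcal L$.} Suppose that it is real. Then its law given the type is $\nu_a(x)$. Take $k$ from Lemma \ref{products}, part 2, and fix a small $\eps>0$. Call a boundary vertex $b$ \emph{high} if $r'_b<\eps$. The path from $b$ to $o$ defines a matrix $M_k$, in which $V_j$ is $x$ plus the contribution of the children off the path. By \eqref{limrde} and the Mecke formula, the $V_j$ are independent with laws $\nu_{a_j}(x)$. Call $b$ \emph{resonant} if $\|M_k\mathbf e\|<1/2$, where $\mathbf e$ is the unit vector along $(1,1/W'_b)$.

We claim that, in the limit, if there is exactly one high vertex $b$ and it is resonant, then $r_o\le\eps$ with conditional probability at least $1/2$. The conditioning here is on $\mathcal L$, the tree with the moduli of its weights, and the boundary marks.

To see this, note that the restriction of $Ge_o$ to $H'$ is $-G'\mathbf u$, where $u_v=\sum_iH_{vi}G_{io}$ and $i$ runs over the deleted vertices. The vector $\mathbf u$ is supported on the boundary, and
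\[
\Im G_{oo}=\eta\|Ge_o\|^2\ge\mathbf u^*(\Im G')\mathbf u .
\]
Up to $o_P(1)$, we may compute $\mathbf u$ on the tree using only the diagonal entries of $G'$; the denominators are almost surely nonzero by Lemma \ref{gauss}. Then $|u_b|$ converges to $\Pi_k(W'_b)$. The phase of the edge at $b$ multiplies $u_b$ and affects no other coordinate.

If $b$ is the only high vertex, then $\kappa'_v\le2\kappa'_b$ for every boundary vertex $v$. So the boundary block of $\Im G'/\Im G'_{bb}$ is tight, and the errors $o_P(1)$ in $\mathbf u$ are harmless. With probability at least $1/2$ over the phase at $b$, the cross term between $b$ and the other coordinates is nonnegative. In that case
\[
\Im G_{oo}\ge\big(|u_b|^2-o_P(1)\big)\Im G'_{bb}.
\]
By \eqref{cocycle}, this says that $\kappa_o/\kappa'_b\ge\|M_k\mathbf e\|^{-2}-o_P(1)$. For resonant $b$ we get $\zeta_o\kappa_o\ge\zeta_b\kappa'_b$, with probability tending to one. Since $F-F'\to0$ uniformly, $r_o\le r'_b+o_P(1)$. This proves the claim.

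Under $\mathcal L$ the rank is uniform. Reverse the paths, using $\bar c_ad_{ab}=\bar c_bd_{ba}$. Lemma \ref{products} then shows that the expected number of boundary vertices that are both high and resonant is at least $4\eps$. The expected number of ordered pairs of distinct high vertices is at most $C_k\eps^2$. Therefore
\[
\eps=\Pp(r_o\le\eps)\ge\tfrac12\,(4\eps-C_k\eps^2),
\]
which is false for small $\eps$.

\emph{Step 5: end of the proof.} Let $s_a$ be the probability under $\mathcal L$ that $\Im W>0$, given the type $a$. By \eqref{limrde}, $1-s_a=\exp\{-\sum_bd_{ab}s_b\}$. By Step 4, $s\ne0$. So the $s_a$ are the survival probabilities of $\mathsf T$, and $\mathcal L(\Im W>0)=\Pp(|\mathsf T|=\infty)$.

The spectrum of a fixed finite graph with Gaussian weights almost surely avoids $x$, by scaling. Hence $\Im W_o=\eta(1+\|G^{(o)}y\|^2)\to0$ on $\{|\mathsf C_o|\le K\}$. The upper limit in part 2 is thus at most $\Pp(|\mathsf T|>K)-\E\,\mathcal L(\Im W>\delta)$, which tends to $0$.
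\end{proof}

\subsection{The resolvent in the localized regime}

\begin{proposition}\label{loc}
Suppose that $\Lambda(x^2)<1$. Let $z=x+\ii\eta$, with $\eta\to0$ and $N\eta\to\infty$. For any vertex $u$, the norm $\|Ge_u\|$ is tight, and $\eta\|G^2e_u\|\to0$ in probability.
\end{proposition}

\begin{proof}
Take $\alpha$ from Lemma \ref{products}, part 1. For a self-avoiding path $\gamma=(u_0,\dots,u_j)$ with $u_0=u$, write
\[
G^\gamma=G^{(u_0,\dots,u_{j-1})},\qquad\Pi_\gamma=\prod_{l<j}\big(-G^{(u_0,\dots,u_{l-1})}_{u_lu_l}H_{u_{l+1}u_l}\big).
\]
Iterating the second identity in \eqref{schur} gives
\begin{equation}\label{saw}
Ge_u=\sum_{j<k}\sum_{|\gamma|=j}\Pi_\gamma G^\gamma_{u_ju_j}e_{u_j}+\sum_{|\gamma|=k}\Pi_\gamma G^\gamma e_{u_k}.
\end{equation}
The same expansion holds in every minor $H^{(U)}$. Apply \eqref{apriori} to the factors of $\Pi_\gamma$ in turn, starting from $u_0$. Given the final minor and the presence of the path, $\Pi_\gamma$ then has bounded moments of every order less than $1$. In particular, the norm of the first sum in \eqref{saw} has $\alpha$-th moment at most $C_k$.

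\emph{Step 1: one path.} Fix $k$ and $\eps>0$. We claim that there is $\delta>0$ with the following property. Let $H'$ be the minor with $U'=U\cup\{u_0,\dots,u_{k-1}\}$ deleted, and suppose that
\begin{equation}\label{good}
\eta\le\delta,\qquad N\eta\ge1/\delta,\qquad|U'|\le\delta N,\qquad\|\psi_n^{(U')}-\psi(x)\|\le\delta .
\end{equation}
Then, for $\Pi_\gamma$ computed in $H^{(U)}$,
\begin{equation}\label{block}
\E\big[|\Pi_\gamma|^\alpha\mid H',\ \gamma\text{ present}\big]\le\sup_w\E\,\Pi_k(w)^\alpha+\eps,
\end{equation}
where the right side uses the types of $\gamma$ in reverse order.

If not, take a sequence of deterministic counterexamples $H'$ with $\delta\to0$. We may assume that the empirical laws of the $W'_v$ converge, type by type, to a family $\tilde\nu$. It has transform $\psi(x)$, and so has no atom at $0$ or $\infty$. We may also assume that $W'_{u_k}\to w\in\C^+\cup\R\cup\{\infty\}$. The neighbors of $u_0,\dots,u_{k-1}$ off the path are uniformly distributed in $H'$. For such a neighbor $v$ and a given vertex $v'$, the mean of $|G'_{vv'}|^2$ is at most $C|G'_{v'v'}|/(N\eta)$.

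If $w=0$, then $G'_{u_ku_k}$ diverges and dominates the Schur complement at $u_{k-1}$. The last factor of $\Pi_\gamma$ then tends to $0$, and so does $\Pi_\gamma$. If $w\ne0$, the off-diagonal entries disappear. Then $|\Pi_\gamma|$ converges in law to $\Pi_k(w)$, computed with independent $V_j\sim(\mathcal R_x\tilde\nu)_{a_j}$. In both cases the $\alpha$-th moments converge, by the bound on a higher moment.

As a function of one of the variables $V_j$ or $-1/w$, the product $\Pi_k(w)^\alpha$ has the form $|AV+B|^{-\alpha}$, with no pole in $\C^+$. Since $\alpha<1$, such a function is at most its Poisson integral. So sweeping each variable to the real line can only increase the expectation. Sweeping turns $\mathcal R_x\tilde\nu$ into $\nu(x)$, since its transform is $\Phi_x(\psi(x))=\psi(x)$. This contradicts the failure of \eqref{block}.

\emph{Step 2: induction over scales.} Fix $k$ with $B_k$ small, and then $\eps$ small. We choose them so that the right side of \eqref{block}, multiplied by the probability that $\gamma$ is present and summed over all paths of length $k$ from $u$, is at most $1/4$. Let $\delta$ be as in Step 1. Choose $\delta'\le\min\{\delta,\eta_0\}$ such that $\|\psi(x+\ii t)-\psi(x)\|\le\delta/4$ for $t\le\delta'$.

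Put $\eta_j=2^j\eta$ for $0\le j\le J$, where $\eta_J\in(\delta'/2,\delta']$. With $C_0$ from \eqref{del}, define
\[
\Omega_j(U)=\Big\{\|\psi_n^{(U)}(x+\ii\eta_l)-\psi(x)\|\le\frac\delta2+\frac{C_0|U|}{N\eta_l}\ \text{ for all }j\le l\le J\Big\}.
\]
This event depends only on $H^{(U)}$. By \eqref{del}, $\Omega_j(U)\subset\Omega_j(U')\subset\Omega_{j+1}(U')$ whenever $U\subset U'$. By \eqref{psilaw},
\[
\Pp(\Omega_0(\emptyset)^c)\le\sum_l\frac C{N\eta_l}\le\frac{2C}{N\eta}\to0 .
\]
Fix an integer $k'$, and set
\[
A_j=\max_{|U|\le k'+kj}\ \max_{v\notin U}\ \E\big[\|G^{(U)}(x+\ii\eta_j)e_v\|^\alpha;\ \Omega_j(U)\big].
\]
Suppose that $|U'|\le k'+k(j+1)$. Then $C_0|U'|/(N\eta_j)\le\delta/2$ for large $n$, uniformly in $j$. So \eqref{good} holds at the scale $\eta_j$ on $\Omega_j(U')$.

Take norms in \eqref{saw} and use the subadditivity of $t^\alpha$. For each path of length $k$, bound the indicator of $\Omega_j(U)$ by that of $\Omega_j(U')$, and apply \eqref{block}. The spectral theorem gives $\|G'(x+\ii\eta_j)e\|\le2\|G'(x+\ii\eta_{j+1})e\|$. We obtain
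\[
A_j\le C+\tfrac14\,2^\alpha A_{j+1}\le C+\tfrac12A_{j+1},\qquad A_J\le(2/\delta')^\alpha .
\]
Thus $A_0\le C_1$ for large $n$, with $C_1$ independent of $k'$. This proves tightness, also in all minors with boundedly many deleted vertices.

\emph{Step 3: the derivative.} Apply $\eta\partial_z$ to \eqref{saw}, with a new value of $k$. In every minor with boundedly many deleted vertices, $\eta\partial_z\log G_{vv}=P_vG_{vv}\to0$ in probability, by Proposition \ref{deloc}. The edges of a path are independent of the minor at its end, and the expected number of paths is bounded. So all terms in which a scalar factor is differentiated are $o_P(1)$. Since $\eta\|(G^\gamma)^2e\|\le\|G^\gamma e\|$,
\[
\eta\|G^2e_u\|\le o_P(1)+\sum_{|\gamma|=k}|\Pi_\gamma|\,\|G^\gamma e_{u_k}\| .
\]
Use \eqref{block} for this $k$, together with \eqref{psilaw}, \eqref{del} and the bound $A_0\le C_1$ for $k'=k$. On an event of probability tending to one, the last sum has $\alpha$-th moment at most $CC_1B_k+o(1)$. Now let $k\to\infty$.
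\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first work with $H$. For a real function $f$, put $F(\lambda)=f((\lambda-x)/\eta)$ and
\[
X=X(f)=\frac1{\sqrt{N\eta}}\Big(\Tr F(H)-N\int F\,\dd\mu\Big).
\]
We show that $X(f)$ converges to $N(0,\sigma^2)$, where $\sigma^2=\vartheta(E)\rho(x)\int f^2$. It suffices to do so along a further subsequence of any given subsequence.

In Steps 1--3, $f(\lambda)=\sum_l\alpha_l/(\lambda-w_l)$ is a finite sum with nonreal poles, and is real on $\R$. Put $z_l=x+\eta w_l$. Resolvents without an argument are taken at $z=x+\ii\eta$. By the Schwarz--Pick lemma, $|G_{uu}(z_l)|$ and $|\Im G_{uu}(z_l)|$ are comparable to $|G_{uu}|$ and $\Im G_{uu}$.

\emph{Step 1: an equation for the characteristic function.} Let $D_u=\Tr F(H)-\Tr F(H^{(u)})$ and $F_{uu}=F(H)_{uu}$. By \eqref{ward},
\[
D_u=\eta\sum_l\alpha_lG_{uu}(z_l)\,\partial_zW_u(z_l),\qquad|D_u|\le\frac{C\,\Im G_{uu}}{|G_{uu}|},\qquad|F_{uu}|\le C|G_{uu}|\,\eta .
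\]
Proposition \ref{deloc}, part 1, shows that $\E|D_u|\to0$. By \eqref{expand},
\[
X=\sqrt{\frac\eta N}\sum_u(1-\E_u)\Big(\frac{F_{uu}}\eta+\beta'_u\Big)+R',\qquad|\beta_u'|\le C,\qquad\E|R'|\le\frac C{\sqrt{N\eta}}.
\]
Multiply by $e^{\ii tX}$ and take expectations. The variable $X_u=X-D_u/\sqrt{N\eta}$ depends only on $H^{(u)}$. So in the $u$-th term we may replace $e^{\ii tX}$ by
\[
e^{\ii tX}-e^{\ii tX_u}=e^{\ii tX}\Big(\frac{\ii tD_u}{\sqrt{N\eta}}+O\Big(\frac{D_u^2}{N\eta}\Big)\Big).
\]
The terms $(1-\E_u)\beta'_u$ and $\E_uF_{uu}/\eta$ are bounded, so they contribute $O(\max_u\E|D_u|)$. The second-order term contributes $O((N\eta)^{-1/2})$, because $|F_{uu}D_u|\le C\eta\,\Im G_{uu}$ and $\E\,\Im G_{uu}\le C$. Thus, locally uniformly in $t$,
\begin{equation}\label{stein}
\E Xe^{\ii tX}=\ii t\,\E\Big[e^{\ii tX}\frac1{N\eta}\sum_uF_{uu}D_u\Big]+o(1).
\end{equation}

We compare $F_{uu}D_u$ with $F^2(H)_{uu}$. By \eqref{schur},
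\[
\big(G(z_l)G(z_{l'})\big)_{uu}=G_{uu}(z_l)G_{uu}(z_{l'})\big(1+y^*G'(z_l)G'(z_{l'})y\big).
\]
The corresponding term of $F_{uu}D_u$ has $G'(z_{l'})^2$ in place of $G'(z_l)G'(z_{l'})$. Use the resolvent identity and $\Im G_{uu}=\eta|G_{uu}|^2(1+\|G'y\|^2)$. This gives
\begin{equation}\label{compare}
\frac1\eta\big|F_{uu}D_u-F^2(H)_{uu}\big|\le C\,\epsilon_u\,\Im G_{uu},\qquad\epsilon_u=\frac{\eta\|G'^2y\|}{\|G'y\|}\le1,
\end{equation}
with $\epsilon_u=0$ if $y=0$. The variable $\epsilon_u$ is angular at $u$. By \eqref{apriori}, the right side of \eqref{compare} therefore tends to $0$ in $L^1$ on any angular event on which $\epsilon_u\to0$ in probability.

\emph{Step 2: the localized regime.} Proposition \ref{loc}, applied to $H^{(u)}$ at the neighbors of $u$, gives $\eta\|G'^2y\|\to0$. When $y\ne0$, we have $\|G'y\|\ge\|y\|^2/\|(H^{(u)}-\bar z)y\|$, which is bounded below in probability. So $\epsilon_u\to0$, and the average in \eqref{stein} may be replaced by $(N\eta)^{-1}\Tr F^2(H)$.

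This is a linear combination of the values $m_n(z_l)$ and $\eta m_n'(z_l)$. By \eqref{locallaw}, Cauchy's estimate and the continuity of $\rho$, it converges in $L^1$ to $\rho(x)\int f^2$. Hence
\begin{equation}\label{ode}
\E Xe^{\ii tX}=\ii t\sigma^2\,\E e^{\ii tX}+o(1).
\end{equation}
Integrating in $t$ gives $\E e^{\ii tX}\to e^{-\sigma^2t^2/2}$.

\emph{Step 3: the delocalized regime.} Pass to a subsequence as in Proposition \ref{deloc}, part 2, and split the sum in \eqref{stein} according to the size of $\mathsf C_u$.

For $y\ne0$, write $W_u=z+\|\mathbf g\|^2\Sigma_u$, where $\mathbf g$ is the standardized Gaussian vector at $u$. The variable $\Sigma_u$ is angular. On the event $\mathcal G=\{\Im\Sigma_u\ge\delta,\ |\Sigma_u|\le1/\delta\}$ we have $|G_{uu}|\le C_\delta$. There $\eta^{-1}|F_{uu}D_u|$ is bounded, and it tends to $0$ because $D_u$ does. The event $\mathcal G^c\cap\{|\mathsf C_u|>K\}$ is also angular. By Proposition \ref{deloc}, its limiting probability is small when $\delta$ is small and $K$ is large. By \eqref{apriori} and $|F_{uu}D_u|\le C\eta\,\Im G_{uu}$, we conclude that
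\[
\lim_{K\to\infty}\limsup_n\ \eta^{-1}\E\big[|F_{uu}D_u|;\ |\mathsf C_u|>K\big]=0 .
\]

On $\{|\mathsf C_u|\le K\}$ we have $\epsilon_u\to0$, since the spectrum of $\mathsf C_u\setminus\{u\}$ almost surely avoids $x$. So there we may replace $F_{uu}D_u$ by $F^2(H)_{uu}$. Components containing a cycle have probability $O(1/N)$, and are negligible by \eqref{apriori}. Given $\mathsf C_u$ and its weights, the rest of the matrix has the law of the corresponding minor. Deleting $\mathsf C_u$ changes $X$ by $O(K/\sqrt{N\eta})$. Consequently
\[
\E\Big[e^{\ii tX}\frac1{N\eta}\sum_uF_{uu}D_u1_{\{|\mathsf C_u|\le K\}}\Big]=\E e^{\ii tX}\sum_{|\tau|\le K}\Pp(\mathsf T=\tau)\rho_\tau(x)\int f^2+o(1).
\]
Letting $K\to\infty$ gives \eqref{ode} with $\sigma^2=\rho_\fin(x)\int f^2$.

\emph{Step 4: general test functions.} For $w$ in a bounded part of $\C^+$, put $f_w=\Im(\cdot-w)^{-1}$. By \eqref{locallaw}, $\|X(f_w)\|_2\le C(\Im w)^{-1/2}$. By Cauchy's estimate, $w\mapsto X(f_w)$ is equicontinuous in $L^2$ on compact subsets of $\C^+$. Also $\|f_w\|_{L^2(\R)}\le C(\Im w)^{-1/2}$.

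Cut off the ends of the path in \eqref{contour}, and replace the rest by a Riemann sum. This approximates the indicator of an interval by functions $f$ of the form already treated. The approximation holds in $L^2(\R)$, and for $X(f)$ it holds in $L^2(\Pp)$ uniformly in $n$. The CLT therefore extends to step functions.

By \eqref{locallaw}, moving an endpoint of an interval by $\eps$ changes $X$ and $L_n$ by $O(\sqrt\eps)$ in $L^2$. This has two consequences. First, the interval $E+\eta[t_1,t_2]$ for $\mathbf S_n$ corresponds to $x+\eta'[t_1+o(1),t_2+o(1)]$ for $H$, where $\eta'=\eta/(2x)$, and the terms $o(1)$ can be dropped. Since $N\eta'\rho(x)/(p\eta)\to\varrho(E)$, the theorem follows for one step function.

Second, let $f$ have bounded variation and support in $(-A,A)$. Outside a countable set, $f=\int1_{[t,A]}\,\dd f(t)$. Rounding $t$ to a grid of mesh $\eps$ gives a step function $f_\eps$. It satisfies $\|L_n(f)-L_n(f_\eps)\|_2\le C\sqrt\eps$ and $\|f-f_\eps\|_{L^2(\R)}\le C\sqrt\eps$. So the theorem holds for $f$. Joint convergence follows from linearity and the Cram\'er--Wold device. \qed

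\end{document}
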